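\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\trans}{^{\mathrm{T}}}

\begin{document}

\begin{center}
{\LARGE\bf Diffusive Relaxation of the Gibbs Sampler\\[3pt]
for Solid-on-Solid and Other Convex\\[7pt]
Gradient Models in Every Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

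\vskip 12pt
\begin{center}{\Large\bf Abstract}\end{center}

We determine the order of the relaxation time of the single-site Gibbs sampler for a broad family of real-valued random surfaces.
On a box of side $L$ in $\Z^{d}$ this time is expected to be of order $L^{2}$.
That is known for $d=1$, and for potentials whose second derivative is bounded away from zero and infinity.
In higher dimensions these results leave out the solid-on-solid potential $|x|$ and every other power $|x|^{p}$ with $p\neq2$.
We prove matching upper and lower bounds of order $L^{2}$, with no logarithmic factors, for every $d\geq1$ and every $p\geq1$ under zero boundary conditions.
The result holds more generally for two classes of even convex potentials that allow corners, linear growth, flat wells or superquadratic growth.
The proof compares the Gibbs sampler of a log-concave density with its Poincar\'e constant, without requiring smoothness and without any loss in the number of variables.
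For potentials of slow growth, the Poincar\'e constant is then read off from a single quantile of a latent Gaussian precision matrix.
For potentials of fast growth it follows from a transport inequality.
We also give consequences for fields on general graphs and for total variation priors.

\vskip 12pt
\noindent\underline{\bf Key Words}:
Gaussian scale mixtures, Glauber dynamics, Log-concave measures, Markov random fields, Poincar\'e inequality, Random surfaces, Spectral gap

\medskip
\noindent\underline{\bf Short/Running Title}: Diffusive Relaxation of Gradient Models

\newpage
\section{Introduction}\label{sec:intro}

A gradient model assigns a real height $\phi_{x}$ to each site $x$ of a box of side $L$ in $\Z^{d}$, with joint density proportional to $\exp\{-\sum_{x\sim y}V(\phi_{x}-\phi_{y})\}$ for an even convex potential $V$ \citep{bll}.
The choice $V(x)=x^{2}$ gives the Gaussian free field.
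The choice $V(x)=|x|$ gives the real-valued solid-on-solid (SOS) model, which is also the total variation prior of image analysis.
The Gibbs sampler, or heat-bath Glauber dynamics, redraws each height at unit rate from its law given the others.
Since the surface should evolve on large scales by a nonlinear heat equation, the relaxation time of the sampler is expected to be of order $L^{2}$, whatever the dimension.

In this article, we prove this for the SOS model, for all the potentials $|x|^{p}$ with $p\geq1$, and for two general classes containing them.
To our knowledge, the problem was open for each $d\geq2$ and each $p\neq2$.

\medskip
\noindent{\bf Existing Results on the Dynamics of Gradient Models:}
For Gaussian targets the conditional means are linear, and the relaxation time can be computed exactly \citep{goodman,amit,roberts}.
\citet{ganguly} proved cutoff for the lattice free field.
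In dimension one the conditional mean of a height is the average of its two neighbors for every potential.
Building on this and on the method of \citet{wilson}, \citet{cll} found the exact spectral gap and proved cutoff for a large class of convex potentials.
For integer heights in one dimension, see \citet{martinelli} and \citet{cmt}; the latter also treat two-dimensional monotone surfaces.
For $d\geq2$ and $V(x)=|x|^{p}$ with $p\neq2$, the conditional means are nonlinear and these exact calculations are unavailable.

A second line of work treats general log-concave targets.
\citet{alz} bound the entropy contraction of the Gibbs sampler by a condition number, which gives the order $L^{2}$ when $0<c\leq V''\leq C$.
They allow non-smooth terms that involve one coordinate at a time.
\citet{goyal} replace strong convexity by isoperimetry, with additional factors in the number of variables; see also \citet{transfer} on passing Poincar\'e inequalities from diffusions to Markov chains.
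For the SOS model, $V''$ is a point mass at the origin, so both bounds on $V''$ fail, and the corners couple different coordinates.
Both bounds fail for every other $p\neq2$ as well.

Equilibrium fluctuations are better understood.
Variances of linear statistics have been bounded without uniform convexity through Gaussian mixtures \citep{biskup,brydges,sellke} and by other methods \citep{magazinov,dario}.
Such bounds control the Poincar\'e constant up to the constant of the Kannan--Lov\'asz--Simonovits problem \citep[see][]{klartag23}.
They do not by themselves control a sampler that moves only along the coordinate axes.

\medskip
\noindent{\bf Our Proposed Approach:}
We split the Langevin generator into its coordinate parts and apply Bochner's identity to each part separately.
This reduces the comparison of the two dynamics to a bound on the diagonal of the Hessian as a quadratic form, which survives at corners and under polynomial growth.
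It then remains to bound the Poincar\'e constant.
For SOS-type potentials we attach latent variables to each edge, given which the field is a centered Gaussian restricted to a symmetric convex set.
Its precision matrix can be arbitrarily close to singular.
We show that this does not matter as long as it happens with probability below an absolute constant.

\medskip
\noindent{\bf Our Key Contributions:}
We obtain
(a) the sharp order $L^{2}$ of the relaxation time in every dimension,
(b) a dimension-free bound on the relaxation time of the Gibbs sampler for log-concave densities with corners,
(c) a bound on the Poincar\'e constant of a log-concave mixture by one quantile of the Poincar\'e constants of its even components, and
(d) a logarithmic Sobolev inequality with constant of order $L^{2}$ for degenerate convex potentials of at least quadratic growth.

\medskip
\noindent{\bf Outline of the Article:}
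Section \ref{sec:models} defines the model.
Section \ref{sec:latent} gives the latent Gaussian representation,
Section \ref{sec:mixture} turns it into a Poincar\'e inequality,
Section \ref{sec:gibbs} passes to the Gibbs sampler,
and Section \ref{sec:main} states the main theorem.
Section \ref{sec:app} gives two applications and Section \ref{sec:disc} discusses what remains open.
The proofs are in the supplementary materials.

\section{Convex Gradient Models}\label{sec:models}

Let $\mathbb{B}=\{1,\dots,L\}^{d}$ and $n=L^{d}$, and let $E$ be the set of edges of $\Z^{d}$ with at least one endpoint in $\mathbb{B}$.
We extend $\phi\in\R^{\mathbb{B}}$ by zero outside $\mathbb{B}$.
For $e=\{x,y\}$ we write $\nabla_{e}\phi=\phi_{x}-\phi_{y}$, with an arbitrary orientation.
Throughout, $V:\R\to[0,\infty)$ is even and convex, with $V(0)=0$ and $\int e^{-V}<\infty$.
The gradient model is
\begin{equation}\label{eq:model}
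\mu_{L}(\mathrm{d}\phi)\propto\exp\Big\{-\sum_{e\in E}V(\nabla_{e}\phi)\Big\}\,\mathrm{d}\phi .
\end{equation}

For a probability measure $\mu\propto e^{-U}$ on $\R^{n}$, let $\E_{i}$ denote conditional expectation given all coordinates except the $i$th.
The Gibbs sampler has generator $\sum_{i}(\E_{i}-I)$ and Dirichlet form $\cE(f)=\sum_{i}\E(f-\E_{i}f)^{2}$.
Its relaxation time and the Poincar\'e constant of $\mu$ are
\[
\trel(\mu)=\sup_{f}\frac{\var(f)}{\cE(f)},\qquad
\CP(\mu)=\sup_{f}\frac{\var(f)}{\E|\nabla f|^{2}} .
\]
The suprema are over non-constant $f\in L^{2}(\mu)$, locally Lipschitz in the second case.
One unit of time corresponds to $n$ updates on average, so the discrete-time random scan sampler has spectral gap $1/(n\trel)$.

\subsection{Latent Gaussian Representation}\label{sec:latent}

Model \eqref{eq:model} is a special case of
\begin{equation}\label{eq:factor}
\mu_{\Lambda}(\mathrm{d}\phi)\propto\exp\Big\{-\sum_{j=1}^{m}V(\lambda_{j}\trans\phi)\Big\}\,\mathrm{d}\phi,
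\end{equation}
where $\Lambda=(\lambda_{1},\dots,\lambda_{m})$ is an $n\times m$ matrix of rank $n$ with non-zero columns.
In \eqref{eq:model} there is one column for each edge, and $\Lambda\Lambda\trans$ is the Dirichlet Laplacian.
The next proposition is a version of the mixture representations of \citet{biskup}, \citet{brydges} and, most closely, \citet{sellke}.

\begin{proposition}\label{prop:latent}
Suppose that $\liminf_{x\to0}V(x)/x^{2}>0$.
Then $\phi\sim\mu_{\Lambda}$ can be coupled with positive variables $\xi=(r_{j},a_{j})_{j\leq m}$ so that, given $\xi$, the vector $\phi$ is a centered Gaussian with precision matrix
\[
\Omega_{r}=\Lambda\,\mathrm{diag}(r_{1}^{-1},\dots,r_{m}^{-1})\,\Lambda\trans
\]
conditioned to lie in a symmetric open convex set.
Moreover $\E\exp(cr_{j})\leq C$ for every $j$, where $c,C>0$ depend only on $V$.
\end{proposition}

The $r_{j}$ are dependent, but we use only their marginal laws.

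\subsection{Poincar\'e Inequalities for Even Mixtures}\label{sec:mixture}

A mixture does not in general inherit a Poincar\'e inequality from its components, because conditional means fluctuate.
If all components are even, then odd functions have conditional mean zero, and even functions have odd derivatives.
This use of parity is due to \citet{klartag09}, and \citet{barthe} applied it to Gaussian mixtures.
We combine it with the reduction of \citet{milman09} to Lipschitz functions, which allows a fixed fraction of the components to be discarded.

\begin{proposition}\label{prop:mixture}
There are absolute constants $\delta_{0},C>0$ with the following property.
Let $\phi$ have a log-concave density $\mu$ on $\R^{n}$, and let $\xi$ be a random variable such that the conditional law $\mu_{\xi}$ of $\phi$ is almost surely even.
If $\CP(\mu_{\xi})\leq Q$ with probability at least $1-\delta_{0}$, then $\CP(\mu)\leq CQ$.
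\end{proposition}

\subsection{Comparison with the Gibbs Sampler}\label{sec:gibbs}

We next bound $\trel$ in terms of $\CP$.
Neither symmetry nor any graphical structure is needed here.

\begin{proposition}\label{prop:compare}
Let $\mu\propto e^{-U}$ with $U\in C^{2}(\R^{n})$ convex.
Suppose that there are $a,b\geq0$ such that, for every $i$ and every $g\in C_{c}^{\infty}(\R^{n})$,
\begin{equation}\label{eq:form}
\E\{(\partial_{ii}U)g^{2}\}\leq a\,\E g^{2}+b\,\E|\nabla g|^{2}.
\end{equation}
Then $\trel(\mu)\leq1+b+a\,\CP(\mu)$.
\end{proposition}

The case $b=0$ is a variance analogue of the bound of \citet{alz}.
What matters for us is that $b$ is added to $\CP$ and does not multiply it.
A constant $b$ absorbs corners, as the following theorem shows, and $b$ of order $L^{2}$ will absorb superquadratic growth.

\begin{theorem}\label{thm:corners}
Let $\mu\propto e^{-U}$ with $U:\R^{n}\to\R$ convex.
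Suppose that for some $M\geq1$ the right partial derivatives satisfy
\begin{equation}\label{eq:increments}
\partial_{i}U(\phi+\mathbf{e}_{i})-\partial_{i}U(\phi)\leq M\qquad\text{for all $i$ and $\phi$},
\end{equation}
where $\mathbf{e}_{i}$ is the $i$th unit vector.
Then $\trel(\mu)\leq12+11M^{2}\CP(\mu)$.
\end{theorem}

\subsection{The Relaxation Time}\label{sec:main}

\noindent{\bf Assumptions on the Potential:}
We write $V'$ for the right derivative and require one of the following conditions.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\liminf_{x\to0}V(x)/x^{2}>0$ and $B=\sup_{x}\{V'(x+1)-V'(x)\}<\infty$.
\item\label{C2} $V\in C^{2}(\R)$, and there are $p\geq2$, $R\geq1$ and $c_{1},c_{2}>0$ such that $c_{1}|x|^{p-2}\leq V''(x)\leq c_{2}|x|^{p-2}$ for $|x|\geq R$.
\end{enumerate}
Condition \ref{C1} covers $|x|^{p}$ for $1\leq p\leq2$, the Huber potential, $\log\cosh x$ and $\sqrt{1+x^{2}}-1$.
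Condition \ref{C2} covers $|x|^{p}$ for $p\geq2$, all non-zero even convex polynomials vanishing at the origin, and flat wells such as $(|x|-1)_{+}^{3}$.
Both conditions are preserved when $V$ is multiplied by a positive constant, so the temperature is arbitrary.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and let $V$ satisfy \ref{C1} or \ref{C2}.
There are constants $c,C>0$, depending only on $d$ and $V$, such that for every $L\geq1$,
\[
cL^{2}\leq\trel(\mu_{L})\leq CL^{2}
\qquad\text{and}\qquad
cL^{2}\leq\CP(\mu_{L})\leq CL^{2}.
\]
Under \ref{C2}, we also have $\Ent(g^{2})\leq CL^{2}\,\E|\nabla g|^{2}$ for all $g\in C_{c}^{\infty}$, where $\Ent(h)=\E(h\log h)-\E h\log\E h$.
\end{theorem}

\begin{remark}
In equilibrium, every square integrable observable therefore has autocorrelation at most $\exp\{-t/(CL^{2})\}$ at lag $t$.
From an initial law with $\chi^{2}$ divergence $A$ from $\mu_{L}$, the total variation distance at time $t$ is at most $\frac{1}{2}\sqrt{A}\exp\{-t/(CL^{2})\}$.
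\end{remark}

\section{Applications}\label{sec:app}

The geometry of the box enters the upper bounds only through a weighted Sobolev inequality.
Under \ref{C1}, it can be dispensed with at the price of one logarithm.

\begin{corollary}\label{cor:general}
Let $V$ satisfy \ref{C1}, and scale $\Lambda$ in \eqref{eq:factor} so that each of its rows has $\ell_{1}$ norm at most one.
Then, with $C$ depending only on $V$,
\[
\trel(\mu_{\Lambda})\leq\frac{C\log(2m)}{\lambda_{\min}(\Lambda\Lambda\trans)} .
\]
\end{corollary}

Thus on any connected graph of bounded degree with a non-empty set of vertices pinned at zero, the SOS model relaxes as fast as the Gaussian free field, up to a factor logarithmic in the number of edges.
The signs of the entries of $\Lambda$ are unrestricted.
For instance, the model on $\mathbb{B}$ with energy $\sum_{x\in\mathbb{B}}|\Delta\phi_{x}|$, where $\Delta$ is the lattice Laplacian, has relaxation time $O\{L^{4}\log(2L)\}$.

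Theorem \ref{thm:corners} also applies directly to posterior distributions, which are not even.
Take a Gaussian likelihood and a total variation prior on a graph of maximum degree $D$, so that
\[
U(\beta)=\tfrac{1}{2}\beta\trans H\beta-z\trans\beta+\tau\sum_{i\sim j}|\beta_{i}-\beta_{j}|
\]
with $H$ positive definite.
Here \eqref{eq:increments} holds with $M=\max(1,\max_{i}H_{ii}+2\tau D)$, and $\CP\leq1/\lambda_{\min}(H)$ by the Brascamp--Lieb inequality.
Hence $\trel\leq12+11M^{2}/\lambda_{\min}(H)$, uniformly in the data $z$ and in the number of parameters.

\section{Discussion}\label{sec:disc}

We have shown that the Gibbs sampler relaxes in time of order $L^{2}$ for the real-valued SOS model, for all powers $|x|^{p}$ with $p\geq1$, and for the classes \ref{C1} and \ref{C2}, in every dimension.
The proof uses neither an explicit eigenfunction nor monotone couplings.

Several related questions are not settled here.
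We bound the spectral gap, and not the mixing time from a worst-case initial surface.
Theorem \ref{thm:main} uses the symmetry $\phi\mapsto-\phi$, so it does not cover tilted boundary conditions, although Theorem \ref{thm:corners} does reduce that case, under \ref{C1}, to a Poincar\'e inequality.
Hard constraints, integer heights, and potentials that are both flat at the origin and subquadratic at infinity are also outside our assumptions.

\section*{Supplementary Materials}
The supplementary materials, which follow the references, contain complete proofs of all the results.

\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}

\begin{center}
{\Large Supplementary Materials for}\\[5pt]
{\Large\bf Diffusive Relaxation of the Gibbs Sampler for Solid-on-Solid\\[3pt] and Other Convex Gradient Models in Every Dimension}
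\end{center}

\section{Proofs of Theoretical Results}

\noindent{\bf Notation:}
Unnumbered constants $c,C$ may change from line to line.
They depend only on $d$ and $V$ unless stated otherwise.
For $\mu\propto e^{-U}$ we write $\cL=\Delta-\nabla U\cdot\nabla$, and $\|\cdot\|_{F}$ is the Frobenius norm.
We use the following known facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1}
Let $U\in C^{2}$ be convex. For $u\in C_{c}^{\infty}$, Bochner's identity gives
\[
\E(\cL u)^{2}=\E\|\nabla^{2}u\|_{F}^{2}+\E\{(\nabla u)\trans\nabla^{2}U\,\nabla u\}\geq\E\|\nabla^{2}u\|_{F}^{2}.
\]
The functions $\cL u$ with $u\in C_{c}^{\infty}$ are dense in the mean-zero subspace of $L^{2}(\mu)$ \citep{cfm}.

\item\label{F2}
If $U$ is smooth and convex, then $\cL$ is essentially self-adjoint on $C_{c}^{\infty}$, and the semigroup $e^{t\cL}$ does not increase Lipschitz constants \citep{bgl}.

\item\label{F3}
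There is an absolute constant $C_{0}$ such that every log-concave $\mu$ satisfies
$\CP(\mu)\leq C_{0}\sup\{\var(f):f\text{ is $1$-Lipschitz}\}<\infty$ \citep{milman09}.

\item\label{F4}
Let $\mu$ be log-concave, and suppose that $\E e^{t(f-\E f)}\leq e^{\sigma^{2}t^{2}/2}$ for all $t\in\R$ and all $1$-Lipschitz $f$.
Then $\Ent(g^{2})\leq C_{1}\sigma^{2}\,\E|\nabla g|^{2}$ for all $g\in C_{c}^{\infty}$, with $C_{1}$ absolute, and consequently $\CP(\mu)\leq C_{1}\sigma^{2}/2$ \citep{milman10}.

\item\label{F5}
A Gaussian with precision matrix $\Omega$, conditioned on an open convex set, has $\CP\leq1/\lambda_{\min}(\Omega)$ \citep{bl}.

\item\label{F6}
Convolution with $\mathrm{N}(0,\eta I)$ increases $\CP$ by at most $\eta$.
If $\sup|U_{k}-U|\to0$, then the corresponding values of $\CP$ and $\trel$ converge.
These are the standard tensorization and bounded perturbation principles \citep{bgl}.
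The second applies to $\trel$ because conditional variances, like variances, are minimal mean squared errors.
\end{enumerate}

\begin{proof}[{\bf Theorem \ref{thm:main}}]
\mbox{}\par\smallskip
\noindent{\bf Upper bounds under \ref{C1}:}
Take the variables $r=(r_{e})_{e\in E}$ of Proposition \ref{prop:latent}.
Since $v\trans\Omega_{r}v=\sum_{e}(\nabla_{e}v)^{2}/r_{e}$, fact \ref{F5} and Lemma \ref{lem:sobolev} below give $\CP(\mu_{\xi})\leq Q(r)$.
By Jensen's inequality,
\[
\E Q(r)\leq CL^{2}\big(\max_{e}\E r_{e}^{d}\big)^{1/d}\leq CL^{2}.
\]
By Markov's inequality, $\CP(\mu_{\xi})\leq CL^{2}/\delta_{0}$ with probability at least $1-\delta_{0}$.
Each $\mu_{\xi}$ is even, so Proposition \ref{prop:mixture} gives $\CP(\mu_{L})\leq CL^{2}$.
Each site has $2d$ neighbors, so \eqref{eq:increments} holds with $M=\max(1,2dB)$.
Theorem \ref{thm:corners} now gives $\trel(\mu_{L})\leq CL^{2}$.

\smallskip
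\noindent{\bf Upper bounds under \ref{C2}:}
Lemma \ref{lem:transport} and \ref{F4} give the logarithmic Sobolev inequality and $\CP(\mu_{L})\leq CL^{2}$.
We have
\[
\partial_{xx}U=\sum_{e\ni x}V''(\nabla_{e}\phi)\leq C\sum_{e\ni x}(1+|\nabla_{e}\phi|^{p-2}),
\]
whereas $V(s)\geq c|s|^{p}-C$.
Lemma \ref{lem:marginal} and H\"older's inequality therefore yield $\E\exp(\partial_{xx}U)\leq C$.
By the variational formula for entropy,
\[
\E\{(\partial_{xx}U)g^{2}\}\leq\Ent(g^{2})+\E g^{2}\,\log\E\exp(\partial_{xx}U)\leq CL^{2}\,\E|\nabla g|^{2}+C\,\E g^{2}.
\]
Thus \eqref{eq:form} holds with $a=C$ and $b=CL^{2}$, and Proposition \ref{prop:compare} gives $\trel(\mu_{L})\leq CL^{2}$.

\smallskip
\noindent{\bf Lower bounds:}
Let $\theta$ be the unit principal eigenvector of the Dirichlet Laplacian on $\mathbb{B}$, so that
\[
\sum_{e}(\nabla_{e}\theta)^{2}=2d\Big(1-\cos\frac{\pi}{L+1}\Big)\leq\frac{d\pi^{2}}{L^{2}}.
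\]
Put $f=\theta\trans\phi$, so that $|\nabla f|=1$.
For any edge $e\ni x$ we have $\E(\phi_{x}-\E_{x}\phi_{x})^{2}\leq\E(\nabla_{e}\phi)^{2}\leq C$, by Lemma \ref{lem:marginal}.
Hence $\cE(f)\leq C$, and both lower bounds follow once we show that $\var(f)\geq cL^{2}$.

Suppose first that $V\in C^{2}$.
Integration by parts gives $\E(f\,\partial_{\theta}U)=1$ and $\E(\partial_{\theta}U)^{2}=\E\partial_{\theta}^{2}U$.
Since $\E f=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cr}
\var(f)\geq\Big\{\sum_{e}(\nabla_{e}\theta)^{2}\,\E V''(\nabla_{e}\phi)\Big\}^{-1}.
\end{equation}
Under \ref{C2}, the bound $\E V''(\nabla_{e}\phi)\leq C$ follows from Lemma \ref{lem:marginal}.
Under \ref{C1}, apply Lemma \ref{lem:trace} with $g=1$ to the conditional law of $\phi_{x}$, where $x\in e\cap\mathbb{B}$.
This gives $\E V''(\nabla_{e}\phi)\leq\E\partial_{xx}U\leq11M^{2}$.
In either case \eqref{eq:cr} is at least $cL^{2}$.

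If $V$ satisfies \ref{C1} but is not $C^{2}$, convolve it with a smooth even probability density supported on $[-\eta,\eta]$.
The result is convex, obeys the same bound $B$, and differs from $V$ by at most $B\eta$ for $\eta\leq1/2$.
The bound on $\var(f)$ just obtained depends only on $d$ and $B$, so it passes to the limit $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem:marginal}
Under \eqref{eq:factor}, for every $j$ and every non-decreasing $G:[0,\infty)\to[0,\infty)$,
\[
\E G(|\lambda_{j}\trans\phi|)\leq\int G(|s|)e^{-V(s)}\,\mathrm{d}s\Big/\int e^{-V(s)}\,\mathrm{d}s .
\]
\end{lemma}

\begin{proof}
The density of $\lambda_{j}\trans\phi$ is proportional to $e^{-V(s)}k(s)$, where $k(s)$ is the integral of the remaining factors over the hyperplane $\{\lambda_{j}\trans\phi=s\}$.
The function $k$ is even, and it is log-concave by Pr\'ekopa's theorem.
It is therefore non-increasing in $|s|$.
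Under the probability density proportional to $e^{-V}$, Chebyshev's association inequality shows that $G(|s|)$ and $k(s)$ have non-positive covariance, which is the claim.
\end{proof}

The next lemma combines the Sobolev and H\"older inequalities in a way that is standard for degenerate conductances \citep[see][]{andres}.

\begin{lemma}\label{lem:sobolev}
There is a constant $C_{d}$, depending only on $d$, such that for all $\rho\in(0,\infty)^{E}$ and $v\in\R^{\mathbb{B}}$,
\[
|v|^{2}\leq Q(\rho)\sum_{e\in E}\frac{(\nabla_{e}v)^{2}}{\rho_{e}},
\qquad\text{where}\quad
Q(\rho)=C_{d}L^{2}\Big(\frac{1}{|E|}\sum_{e\in E}\rho_{e}^{d}\Big)^{1/d}.
\]
\end{lemma}

\begin{proof}
Write $S=\sum_{e}(\nabla_{e}v)^{2}/\rho_{e}$, and note that $|E|\leq2dL^{d}$.
For $d=1$, we have $v_{x}^{2}\leq(\sum_{e}|\nabla_{e}v|)^{2}\leq S\sum_{e}\rho_{e}$, and we sum over $x$.

For $d\geq2$, apply the Sobolev inequality $\|h\|_{d/(d-1)}\leq\sum_{e}|\nabla_{e}h|$ on $\Z^{d}$ to $h=|v|^{\alpha}$, with $\alpha=2(d-1)/d\geq1$.
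Since $(\alpha-1)/2+1/d+1/2=1$, H\"older's inequality gives
\[
\|v\|_{2}^{\alpha}
\leq\alpha\sum_{e=\{x,y\}}\big(|v_{x}|^{\alpha-1}+|v_{y}|^{\alpha-1}\big)|\nabla_{e}v|
\leq C\|v\|_{2}^{\alpha-1}\Big(\sum_{e}\rho_{e}^{d/2}\Big)^{1/d}S^{1/2}.
\]
Divide by $\|v\|_{2}^{\alpha-1}$, square, and bound the power mean of order $d/2$ by that of order $d$.
\end{proof}

\begin{proof}[{\bf Proposition \ref{prop:latent}}]
For $x>0$, convexity gives $V'(x)\geq V(x)/x$, and $V'$ is non-decreasing.
The hypothesis therefore provides $\varepsilon>0$ with $V'(x)\geq\varepsilon x/\sqrt{1+x^{2}}$ for all $x>0$.
Thus
\[
h(x)=\exp\{-V(x)+\varepsilon\sqrt{1+x^{2}}\}
\]
is even, continuous and non-increasing in $|x|$.
We use the classical integral
\begin{equation}\label{eq:gig}
\int_{0}^{\infty}r^{-1/2}\exp\Big(-\frac{A}{2r}-\frac{\varepsilon^{2}r}{2}\Big)\,\mathrm{d}r=\frac{\sqrt{2\pi}}{\varepsilon}\,e^{-\varepsilon\sqrt{A}},\qquad A>0.
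\end{equation}
Put $x_{j}=\lambda_{j}\trans\phi$, and give $(\phi,r,a)$, with $r_{j},a_{j}>0$, the joint density proportional to
\[
\prod_{j=1}^{m}\one\{h(x_{j})>a_{j}\}\;r_{j}^{-1/2}\exp\Big(-\frac{1+x_{j}^{2}}{2r_{j}}-\frac{\varepsilon^{2}r_{j}}{2}\Big).
\]
By \eqref{eq:gig}, the marginal law of $\phi$ is $\mu_{\Lambda}$.
Given $(r,a)$, the density of $\phi$ is proportional to $\exp(-\phi\trans\Omega_{r}\phi/2)$ on $\bigcap_{j}\{h(x_{j})>a_{j}\}$.
This set is an intersection of symmetric open slabs, some of which may be the whole space.

Using \eqref{eq:gig} at $\varepsilon$ and at $\varepsilon/2$, we get
\[
\E\{\exp(3\varepsilon^{2}r_{j}/8)\mid\phi\}=2\exp\big\{(\varepsilon/2)\sqrt{1+x_{j}^{2}}\big\}.
\]
Since $e^{-V(x)}\leq h(0)e^{-\varepsilon\sqrt{1+x^{2}}}$, Lemma \ref{lem:marginal} bounds the expectation of the right side by a constant depending only on $V$.
\end{proof}

\begin{proof}[{\bf Proposition \ref{prop:mixture}}]
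Adding independent $\mathrm{N}(0,\eta I)$ noise to $\phi$ preserves log-concavity and evenness, and by \ref{F6} it replaces $Q$ by $Q+\eta$.
Testing on $C_{c}^{\infty}$ shows that $\CP(\mu)$ is at most the lower limit, as $\eta\to0$, of the smoothed Poincar\'e constants.
So we may assume that $\mu\propto e^{-U}$ with $U$ smooth, even and convex.

Write $P=\CP(\mu)$, which is finite by \ref{F3}, and let $G$ be the event $\{\CP(\mu_{\xi})\leq Q\}$.
An odd Lipschitz function $g$ has mean zero under each $\mu_{\xi}$.
Hence
\begin{equation}\label{eq:odd}
\E(g^{2}\one_{G})\leq Q\,\E|\nabla g|^{2}.
\end{equation}
The odd and even parts of a $1$-Lipschitz function are $1$-Lipschitz and uncorrelated, so we treat them separately.

\smallskip
\noindent{\bf The odd part:}
Let $f$ be odd and $1$-Lipschitz.
Then $\E f^{2}\leq P$.
The Poincar\'e inequality applied to $f^{2}$ gives $\E f^{4}\leq(\E f^{2})^{2}+4P\,\E f^{2}\leq5P^{2}$.
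By \eqref{eq:odd} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:oddpart}
\var(f)\leq Q+\sqrt{5\delta_{0}}\,P.
\end{equation}

\noindent{\bf The even part:}
Let $f$ be even and $1$-Lipschitz.
For $\tau>0$ put
\[
u=(I-\tau\cL)^{-1}f=\int_{0}^{\infty}e^{-s}e^{\tau s\cL}f\,\mathrm{d}s .
\]
By \ref{F2}, $u$ is even and $1$-Lipschitz, and it lies in the domain of $\cL$.
Since $\lambda^{2}/(1+\tau\lambda)^{2}\leq\lambda/(4\tau)$ for $\lambda\geq0$, the spectral theorem gives
\[
\E(\cL u)^{2}\leq\frac{\E|\nabla f|^{2}}{4\tau}\leq\frac{1}{4\tau},
\qquad
\E(f-u)^{2}=\tau^{2}\,\E(\cL u)^{2}\leq\frac{\tau}{4}.
\]
By \ref{F2} and symmetrization, there are even $u_{k}\in C_{c}^{\infty}$ with $u_{k}\to u$ and $\cL u_{k}\to\cL u$ in $L^{2}(\mu)$.
Then also $\nabla u_{k}\to\nabla u$ in $L^{2}(\mu)$.
Each $\partial_{i}u_{k}$ is odd, so \eqref{eq:odd}, summed over $i$, and \ref{F1} give
\[
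\E(|\nabla u_{k}|^{2}\one_{G})\leq Q\,\E\|\nabla^{2}u_{k}\|_{F}^{2}\leq Q\,\E(\cL u_{k})^{2}.
\]
Let $k\to\infty$ and use $|\nabla u|\leq1$ outside $G$.
We obtain $\E|\nabla u|^{2}\leq Q/(4\tau)+\delta_{0}$, and hence
\begin{equation}\label{eq:evenpart}
\var(f)\leq2\E(f-u)^{2}+2\var(u)\leq\frac{\tau}{2}+P\Big(\frac{Q}{2\tau}+2\delta_{0}\Big).
\end{equation}

Combining \eqref{eq:oddpart} and \eqref{eq:evenpart} with \ref{F3},
\[
P\leq C_{0}\Big(Q+\frac{\tau}{2}\Big)+C_{0}P\Big(\frac{Q}{2\tau}+\sqrt{5\delta_{0}}+2\delta_{0}\Big).
\]
Choose $\tau=2C_{0}Q$, and choose $\delta_{0}$ so that $C_{0}(\sqrt{5\delta_{0}}+2\delta_{0})\leq1/4$.
The last term is then at most $P/2$, and $P\leq2C_{0}(1+C_{0})Q$.
\end{proof}

\begin{proof}[{\bf Proposition \ref{prop:compare}}]
For $u\in C_{c}^{\infty}$, write $-\cL u=\sum_{i}h_{i}$, where $h_{i}=(\partial_{i}U)\partial_{i}u-\partial_{ii}u$.
Integration by parts in the $i$th coordinate gives
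\[
\E_{i}h_{i}=0,\qquad
\E h_{i}^{2}=\E(\partial_{ii}u)^{2}+\E\{(\partial_{ii}U)(\partial_{i}u)^{2}\}.
\]
Apply \eqref{eq:form} to $g=\partial_{i}u$ and sum over $i$ to get
\[
\sum_{i}\E h_{i}^{2}\leq(1+b)\,\E\|\nabla^{2}u\|_{F}^{2}+a\,\E|\nabla u|^{2}.
\]
Next,
\[
\E|\nabla u|^{2}=-\E\{(u-\E u)\cL u\}\leq\{\CP\,\E|\nabla u|^{2}\}^{1/2}\{\E(\cL u)^{2}\}^{1/2},
\]
so that $\E|\nabla u|^{2}\leq\CP\,\E(\cL u)^{2}$.
Together with \ref{F1}, this gives $\sum_{i}\E h_{i}^{2}\leq K\,\E(\cL u)^{2}$, where $K=1+b+a\CP$.
Therefore, for any mean-zero $f\in L^{2}(\mu)$,
\[
-\E(f\cL u)=\sum_{i}\E\{(f-\E_{i}f)h_{i}\}\leq\{K\,\cE(f)\}^{1/2}\{\E(\cL u)^{2}\}^{1/2}.
\]
By \ref{F1} we may let $-\cL u\to f$ in $L^{2}(\mu)$, which gives $\var(f)\leq K\cE(f)$.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $W\in C^{2}(\R)$ be convex with $\int e^{-W}<\infty$, and suppose that $W'(s+1)-W'(s)\leq M$ for all $s$, where $M\geq1$.
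Then, for every $g\in C^{1}(\R)$,
\[
\int W''g^{2}e^{-W}\leq11\int\big(M^{2}g^{2}+g'^{2}\big)e^{-W}.
\]
\end{lemma}

\begin{proof}
Let $s_{0}$ minimize $W$, and note that $|W'|\leq M$ on $[s_{0}-1,s_{0}+1]$.
Let $J_{s}=[s-1/M,s]$ if $s\geq s_{0}$, and $J_{s}=[s,s+1/M]$ otherwise.

We claim that $W(t)\leq W(s)+1$ for $t\in J_{s}$.
If $t$ lies between $s$ and $s_{0}$, then $W(t)\leq W(s)$.
Otherwise $|t-s_{0}|\leq1/M$, and $W(t)\leq W(s_{0})+1$.

For $t\in J_{s}$ we also have $g(s)^{2}\leq2g(t)^{2}+(2/M)\int_{J_{s}}g'^{2}$.
Averaging over $t\in J_{s}$ and using the claim,
\[
g(s)^{2}e^{-W(s)}\leq2e\int_{s-1}^{s+1}\big\{Mg(t)^{2}+M^{-1}g'(t)^{2}\big\}e^{-W(t)}\,\mathrm{d}t .
\]
Multiply by $W''(s)$ and integrate in $s$.
The lemma follows from $\int_{t-1}^{t+1}W''\leq2M$ and $4e<11$.
\end{proof}

\begin{proof}[{\bf Theorem \ref{thm:corners}}]
If $U$ is smooth, Lemma \ref{lem:trace} applied along the $i$th coordinate gives \eqref{eq:form} with $a=11M^{2}$ and $b=11$.
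Proposition \ref{prop:compare} then applies.

In general, let $U_{\eta}$ be the convolution of $U$ with a smooth even probability density supported on $[-\eta,\eta]^{n}$, where $\eta\leq1/n$.
It is convex and satisfies \eqref{eq:increments}.
For $|t|\leq1$, condition \eqref{eq:increments} gives
\[
U(\phi+t\mathbf{e}_{i})+U(\phi-t\mathbf{e}_{i})-2U(\phi)\leq2M|t|.
\]
Convexity gives $U(\phi\pm z)\leq n^{-1}\sum_{i}U(\phi\pm nz_{i}\mathbf{e}_{i})$.
Combining these two inequalities with Jensen's inequality, $0\leq U_{\eta}-U\leq nM\eta$.
We let $\eta\to0$ and use \ref{F6}.
\end{proof}

The last lemma adapts the triangular transport argument of \citet{talagrand} and \citet{klartag14}.
The entropy term of the transport compensates for the flat part of $V$.

\begin{lemma}\label{lem:transport}
Under \ref{C2}, the measure $\mu_{L}$ satisfies the hypothesis of \ref{F4} with $\sigma^{2}=CL^{2}$.
\end{lemma}

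\begin{proof}
Fix an ordering of $\mathbb{B}$.
Let $\nu$ be a probability measure whose density is continuous and positive on a closed cube and zero elsewhere.
Let $T$ be the Knothe--Rosenblatt map from $\mu_{L}$ to $\nu$.
Its component $T_{x}$ is bounded, depends only on the coordinates up to $x$, and is increasing and $C^{1}$ in $\phi_{x}$.
Put $v=T(\phi)-\phi$, extended by zero outside $\mathbb{B}$.
All expectations are under $\phi\sim\mu_{L}$.

\smallskip
\noindent{\bf The entropy identity:}
The change of variables formula gives
\[
\KL(\nu\|\mu_{L})=\E\Big\{U(\phi+v)-U(\phi)-\sum_{x}\log(1+\partial_{x}v_{x})\Big\}.
\]
Integration by parts in $\phi_{x}$ gives $\E(v_{x}\,\partial_{x}U)=\E\partial_{x}v_{x}$.
Consequently
\begin{equation}\label{eq:kl}
\KL(\nu\|\mu_{L})=\sum_{e\in E}\E D_{e}+\sum_{x\in\mathbb{B}}\E F(\partial_{x}v_{x}),
\end{equation}
where
\[
D_{e}=V(\nabla_{e}\phi+\nabla_{e}v)-V(\nabla_{e}\phi)-V'(\nabla_{e}\phi)\nabla_{e}v\geq0
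\]
and $F(t)=t-\log(1+t)\geq\frac{1}{4}\min(t^{2},|t|)$ for $t>-1$.

\smallskip
\noindent{\bf A bound for one edge:}
Fix $e=\{x,y\}$, where $x\in\mathbb{B}$ and $y$ either precedes $x$ or lies outside $\mathbb{B}$.
Condition on all coordinates except $s=\phi_{x}$.
The conditional density is proportional to $e^{-W(s)}$, where $W(s)=\sum_{z\sim x}V(s-\phi_{z})$.
Let $w(s)=v_{x}-v_{y}$ and $\bar w=\min(|w|,1)$.
Since $v_{y}$ does not depend on $s$, we have $w'=\partial_{x}v_{x}$.

Taylor's formula gives
\[
D_{e}=\int_{0}^{|w|}(|w|-t)\,V''\{s-\phi_{y}+t\,\mathrm{sign}(w)\}\,\mathrm{d}t,
\]
and $V''\geq c_{1}$ outside $[-R,R]$.
It follows that
\begin{equation}\label{eq:bregman}
D_{e}\geq c_{1}\bar w^{2}/2\ \text{ if }|s-\phi_{y}|\geq R+1,
\qquad
D_{e}\geq c_{1}w^{2}/8\ \text{ if }|w|\geq8R.
\end{equation}
The second bound implies $w^{2}\leq C(\bar w^{2}+D_{e})$ for every $s$.

Let $I=[\phi_{y}-R-2,\phi_{y}+R+2]$, of length $\ell=2R+4$, and put
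\[
\rho_{e}=\exp\big(\ell^{2}\max_{I}W''\big)\geq1 .
\]
This does not depend on $s$.
Suppose that $|s-\phi_{y}|<R+1$.
Choose a direction in which the derivative of $W$ at $s$ is non-positive.
Let $\Gamma$ be the segment from $s$ to the end of $I$ in that direction, and let $J$ be the last piece of $\Gamma$ of unit length.
By Taylor's formula, $e^{-W(s)}\leq\rho_{e}e^{-W(t)}$ for all $t\in\Gamma$.

For $t\in J$ we have $\bar w(s)\leq\bar w(t)+\min(1,\int_{\Gamma}|w'|)$.
Splitting $\Gamma$ according to whether $|w'|\leq1$,
\[
\min\Big(1,\int_{\Gamma}|w'|\Big)^{2}\leq2\ell\int_{\Gamma}\min(w'^{2},|w'|)\leq8\ell\int_{\Gamma}F(w').
\]
The first bound in \eqref{eq:bregman} applies on $J$.
Averaging over $t\in J$, we obtain
\[
\frac{\bar w(s)^{2}e^{-W(s)}}{\rho_{e}}\leq C\int_{\R}\{D_{e}+F(w')\}e^{-W(t)}\,\mathrm{d}t .
\]
Integrate this over $|s-\phi_{y}|<R+1$, and use the first bound in \eqref{eq:bregman} for the other values of $s$.
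Then use $w^{2}\leq C(\bar w^{2}+D_{e})$ and $\rho_{e}\geq1$, and take expectations.
This gives
\[
\E\{(\nabla_{e}v)^{2}/\rho_{e}\}\leq C\,\E\{D_{e}+F(\partial_{x}v_{x})\}.
\]
Each site belongs to $2d$ edges, so \eqref{eq:kl} yields
\begin{equation}\label{eq:energy}
\E\sum_{e}(\nabla_{e}v)^{2}/\rho_{e}\leq C\,\KL(\nu\|\mu_{L}).
\end{equation}

\noindent{\bf Concentration:}
For $t\in I$ and $z\sim x$ we have $|t-\phi_{z}|\leq R+2+|\phi_{x}-\phi_{y}|+|\phi_{x}-\phi_{z}|$.
Hence
\[
\log\rho_{e}\leq C\sum_{e'\ni x}(1+|\nabla_{e'}\phi|^{p-2}).
\]
Since $V(s)\geq c|s|^{p}-C$, Lemma \ref{lem:marginal} and H\"older's inequality give $\E\rho_{e}^{d}\leq C$.
Therefore $\E Q(\rho)\leq CL^{2}$.
Lemma \ref{lem:sobolev}, the Cauchy--Schwarz inequality and \eqref{eq:energy} now give
\[
\E|v|\leq\{2\sigma^{2}\,\KL(\nu\|\mu_{L})\}^{1/2},\qquad\sigma^{2}=CL^{2}.
\]

Finally, let $f$ be $1$-Lipschitz, let $t\in\R$, and let $A$ be a cube.
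Take $\nu\propto e^{tf}\one_{A}\,\mu_{L}$ and write $\kappa=\KL(\nu\|\mu_{L})$.
Since $|\int f\,\mathrm{d}\nu-\E f|\leq\E|v|$,
\[
\log\E(e^{tf}\one_{A})=t\int f\,\mathrm{d}\nu-\kappa
\leq t\,\E f+|t|\sqrt{2\sigma^{2}\kappa}-\kappa
\leq t\,\E f+\frac{\sigma^{2}t^{2}}{2}.
\]
Letting $A$ increase to $\R^{n}$ completes the proof.
\end{proof}

\begin{proof}[{\bf Corollary \ref{cor:general}}]
By Proposition \ref{prop:latent} and a union bound, $\max_{j}r_{j}\leq C\log(2m)$ with probability at least $1-\delta_{0}$.
On this event $\lambda_{\min}(\Omega_{r})\geq\lambda_{\min}(\Lambda\Lambda\trans)/\{C\log(2m)\}$.
Fact \ref{F5} and Proposition \ref{prop:mixture} give $\CP(\mu_{\Lambda})\leq C\log(2m)/\lambda_{\min}(\Lambda\Lambda\trans)$.

Since $|\Lambda_{ij}|\leq1$, the increment in \eqref{eq:increments} is at most $B\sum_{j}|\Lambda_{ij}|\leq B$.
Theorem \ref{thm:corners} therefore applies with $M=\max(1,B)$.
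Its additive constant is absorbed because $\lambda_{\min}(\Lambda\Lambda\trans)\leq\min_{i}\sum_{j}\Lambda_{ij}^{2}\leq1$.
\end{proof}

\end{document}
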